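\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title[The mass-critical NLS outside a convex obstacle]{Global well-posedness and scattering for the mass-critical nonlinear Schr\"odinger equation outside a strictly convex obstacle}
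\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the defocusing mass-critical nonlinear Schr\"odinger equation, with Dirichlet conditions outside a smooth strictly convex obstacle in $\R^d$, $d\geq2$, is globally well-posed for arbitrary data in $L^2$. All solutions scatter and obey space-time bounds that depend only on their mass. No symmetry or additional regularity is assumed.

The bounds are transferred from Dodson's theorem on $\R^d$ by induction on the mass, following the scheme that Killip, Visan, and Zhang introduced for Fourier truncations. The boundary takes the place of their slowly varying multiplier.

The main new linear estimate says that the Dirichlet flow, composed with the inverse of the free flow, has bounded $2$-variation.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^d$, $d\geq 2$, be a compact convex set whose boundary $\Gamma$ is smooth and has strictly positive principal curvatures. Our subject is the equation
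\begin{equation}\label{NLS}
iu_t=-\Delta u+|u|^{\frac4d}u \quad\text{in } \Omega:=\R^d\setminus K, \qquad u|_\Gamma=0. \tag{$\mathrm{NLS}_\Omega$}
\end{equation}
With $p:=2+\frac4d$, its Hamiltonian is $\int_\Omega\frac12|\nabla u|^2+\frac1p|u|^p\,dx$. We work with data in $L^2$, the scaling-critical space, where this quantity is in general infinite.

\begin{defn}
A \emph{solution} on an interval $I$ is a function that belongs to $C_tL^2_x\cap L^p_{t,x}$ on compact subintervals and obeys Duhamel's formula for the Dirichlet Laplacian $\Delta_\Omega$. Functions on $\Omega$ are always extended by zero to $\R^d$.
\end{defn}

In the absence of an obstacle, the large-data problem was solved by Dodson, after earlier work on radial data such as \cite{KTV}.

\begin{thm}[Dodson, \cite{Dodson3,Dodson2}]\label{T:Dodson}
For $d\geq2$ and $u_0\in L^2(\R^d)$, the equation $iu_t=-\Delta u+|u|^{4/d}u$ on $\R^d$ has a unique global solution with $u(0)=u_0$, and $\|u\|_{L^p(\R\times\R^d)}\leq C(\|u_0\|_2)$.
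\end{thm}

We prove that an obstacle does not change this conclusion.

\begin{thm}[Scattering outside a convex obstacle]\label{T:main}
For every $u_0\in L^2(\Omega)$ there is a unique global solution to \eqref{NLS} with $u(0)=u_0$. It depends continuously on $u_0$ and obeys
$$
\|u\|_{L^p(\R\times\Omega)}\leq C(K,\|u_0\|_2).
$$
Moreover, $e^{-it\Delta_\Omega}u(t)$ and $e^{-it\Delta}u(t)$ both converge in $L^2$ as $t\to\pm\infty$.
\end{thm}

Dodson's proof uses Galilei boosts, Fourier projections, and an interaction Morawetz estimate. The first two destroy the boundary condition and the third acquires boundary terms. Nevertheless, boosts remain a source of non-compactness. A wave packet of width $N^{-1}$ and frequency $\xi$ that grazes $\Gamma$ sees, in its own units, a wall that recedes with acceleration about $|\xi|^2N^{-3}$. When this number is of order one, a new limiting equation appears, which we must also solve.

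\begin{thm}[Scattering on a half-space with a constant force]\label{T:stark}
Write $x=(x',y)\in\R^{d-1}\times\R$. For every $v_0\in L^2(\{y>0\})$, the problem
\begin{equation}\label{stark}
iv_t+\Delta v+yv=|v|^{\frac4d}v\quad\text{for }y>0,\qquad v|_{y=0}=0
\end{equation}
has a unique global solution with $v(0)=v_0$, and $\|v\|_{L^p_{t,x}}\leq C(\|v_0\|_2)$.
\end{thm}

The constants in both theorems come from an argument by contradiction and are not explicit. We do not treat the focusing equation, or obstacles whose curvature vanishes somewhere.

\subsection{Prior Work}
Burq, G\'erard, and Tzvetkov \cite{BGT} proved local smoothing estimates, and Strichartz estimates with a loss, outside non-trapping obstacles. For strictly convex obstacles, Ivanovici \cite{Ivanovici} obtained all the non-endpoint Strichartz estimates without loss. Her theorem gives local well-posedness for \eqref{NLS} in $L^2$ and scattering for small mass.

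Large-data scattering in exterior domains has been studied mainly in the energy space. For powers strictly between the mass-critical and energy-critical ones, see Planchon--Vega \cite{PV,PV2}, Ivanovici--Planchon \cite{IP}, and Blair--Smith--Sogge \cite{BSS}. The energy-critical equation in three dimensions was solved by Li, Smith, and Zhang \cite{LSZ} for radial data outside a ball, and by Killip, Visan, and Zhang \cite{KVZ:obstacle} in general. The last paper is the closest precedent for Theorem~\ref{T:main}. Boosts are not a symmetry of $\dot H^1$, so the accelerating wall does not appear there. Much of that paper is spent showing that a reflected wave packet does not focus again.

At the level of $L^2$, even inverse Strichartz inequalities are difficult without translation invariance; see \cite{JKV,Jao} for Schr\"odinger operators with potentials. Recent progress on the mass-critical equation includes global well-posedness on $\mathbb T^2$ at all positive regularities, by Herr and Kwak \cite{HerrKwak}, and a new proof of Theorem~\ref{T:Dodson} in the plane, by Wang \cite{Wang}. We know of no earlier result for general large $L^2$ data outside an obstacle.

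\subsection{Transferring space-time bounds}
Our scheme comes from \cite[\S4]{KVZ}. There, Killip, Visan, and Zhang bound solutions of a Fourier-truncated equation to which the proof of Theorem~\ref{T:Dodson} does not apply. They use that theorem only as a black box, and they induct on the mass in the manner of Bourgain \cite{Bourgain}. A concentrated solution perceives their multiplier as a constant, and so inherits Dodson's bounds. Any other solution is compared with solutions of smaller mass. This avoids a nonlinear profile decomposition, which would have too many cases.

We apply the same dichotomy with the boundary in place of the multiplier. A concentrated solution usually perceives either no obstacle, a flat wall, or an instantaneous collision. Dodson's theorem then shows that it sheds radiation. By convexity, part of this radiation is never deflected, and removing that part lowers the mass. In particular, we never need to follow a wave through a collision. The only exceptions are solutions that perceive the whole of $K$ or the accelerating wall. These require a separate argument.

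To begin the induction we must find a point of concentration. This is made possible by the following estimate, a quantum form of the fact that a billiard trajectory in $\Omega$ is deflected at most once.

\begin{thm}[Bounded variation of the Dirichlet flow]\label{T:var}
Let $\psi\in L^2(\Omega)$ and $w(t):=e^{-it\Delta}e^{it\Delta_\Omega}\psi$. For all $t_0<\dots<t_n$,
$$
\sum_{k=1}^n\|w(t_k)-w(t_{k-1})\|_{L^2(\R^d)}^2\lsm_K\|\psi\|_2^2 .
$$
\end{thm}

In the language of Koch and Tataru \cite{KochTataru}, Dirichlet waves belong to $V^2_\Delta$. They therefore inherit both the Strichartz estimates and the inverse Strichartz theorem from $\R^d$. This also gives a new proof of Ivanovici's estimates.

\subsection{Outline of Proof}
There are three main steps.

\noindent$\;\bullet$ Theorem~\ref{T:var} is proved in Section~\ref{S:3}. We place the trace of a free wave and the normal derivative of a Dirichlet wave in dual spaces on $\R\times\Gamma$. These spaces are Schr\"odinger analogues of those used by Tataru \cite{Tataru} for the wave equation.

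\noindent$\;\bullet$ Proposition~\ref{P:compact} is the induction on mass. It shows that a failure of Theorem~\ref{T:main} or~\ref{T:stark} produces a solution with precompact orbit, as in the method of Kenig and Merle \cite{KenigMerle}. The limiting geometries that it requires are classified in Section~\ref{S:4}.

\noindent$\;\bullet$ Proposition~\ref{P:rigid} excludes such solutions. We separate incoming from outgoing waves far from the obstacle, an idea due to Enss \cite{Enss} and used for NLS in \cite{KTV}. This gains enough decay or regularity to apply a virial or Morawetz identity.

Section~\ref{S:7} puts these steps together.

\section{Preliminaries}

We write $F(u):=|u|^{p-2}u$ and $L^p(I):=L^p(I\times\R^d)$, and we place the origin in the interior of $K$. Inner products are linear in the second variable.

\begin{defn}[Frames]
A \emph{frame} is a transformation of the form
$$
[gu](t,x)=N^{-\frac d2}e^{i(\theta+x\cdot\xi-t|\xi|^2)}\,u\bigl(t_0+N^{-2}t,\ x_0+N^{-1}(x-2t\xi)\bigr).
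$$
For $\cK\subset\R^{1+d}$, we let $g\cK$ be the set of $(t,x)$ for which the argument of $u$ above lies in $\cK$. A sequence of frames \emph{converges} if its parameters do, with $N$ tending to a positive limit.
\end{defn}

Frames form a group. They preserve the equation on $\R^d$, the mass, the $L^p_{t,x}$ norm, and convexity in $\R^{1+d}$. They also preserve the following norm.

\begin{defn}
For right-continuous $u:I\to L^2(\R^d)$ and $w(t):=e^{-it\Delta}u(t)$, let
$$
\|u\|_{X(I)}:=\sup_{t\in I}\|w(t)\|_2+\sup_{t_0<\dots<t_n}\Bigl(\sum_k\|w(t_k)-w(t_{k-1})\|_2^2\Bigr)^{1/2}.
$$
If this is finite, then $w$ has limits at both ends of $I$. We write $X=X(\R)$.
\end{defn}

We recall the linear profile decomposition \cite{MerleVega,BegoutVargas}. If $\phi_n$ is bounded in $L^2$ and $\eps>0$, then along a subsequence there are finitely many $\phi^j\in L^2$ and frames $g_n^j$ such that $e^{it\Delta}\phi_n$ is within $\eps$ of $\sum_j(g_n^j)^{-1}e^{it\Delta}\phi^j$ in $L^p(\R)$.

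\begin{lem}[Properties of $X$]\label{L:X}
\textup{(i)} If $\frac2q+\frac dr=\frac d2$ and $q>2$, then $\|u\|_{L^q_tL^r_x}\lsm\|u\|_X$.

\textup{(ii)} Bounded subsets of $X$ are precompact in $L^2_{\rm loc}(\R^{1+d})$.

\textup{(iii)} If $u_n$ is bounded in $X$ and $\|u_n\|_{L^p(\R)}\not\to0$, then along a subsequence there are frames $g_n$ with $g_nu_n\to v\neq0$ in $L^2_{\rm loc}$.
\end{lem}

\begin{proof}
Suppose $\|u\|_X\leq1$. Stopping each time $w$ has moved by $2^{-j}$ gives $w=\sum_{j\geq0}w_j$, where $w_j$ is a step function with $O(4^j)$ steps and $\sup_t\|w_j(t)\|_2\lsm2^{-j}$; cf.\ \cite{HHK}. The free Strichartz estimates give $\|e^{it\Delta}w_j\|_{L^q_tL^r_x}\lsm2^{-j(1-2/q)}$, which proves (i). Thus $u$ is close, in both $L^p_{t,x}$ and $L^\infty_tL^2_x$, to a sum of boundedly many functions $1_J(t)e^{it\Delta}\phi$. Free waves with bounded data are precompact in $L^2_{\rm loc}$ by local smoothing, so (ii) follows.

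For (iii), note that $\iint\overline{F(u_n)}u_n\gtrsim1$ along a subsequence, while $F(u_n)$ is bounded in $L^{p'}$. Hence the pairing of $F(u_n)$ with some $1_{J_n}e^{it\Delta}\phi_n$, with $\phi_n$ bounded, stays away from zero. The same is then true for one of the profiles of $\phi_n$, and so $\iint|g_nu_n|^{p-1}|e^{it\Delta}\phi|\gtrsim1$ for some frames $g_n$ and some $\phi\in L^2$. This is incompatible with $g_nu_n\to0$ in $L^2_{\rm loc}$. Now apply (ii).
\end{proof}

We use the Christ--Kiselev lemma \cite{ChristKiselev} in the following form.

\begin{lem}\label{L:CK}
Let $U(t,s)$ be a unitary propagator that obeys the homogeneous $L^p_{t,x}$ Strichartz estimate. Let $Z$ be a space-time seminorm such that
\begin{equation}\label{atom}
\Bigl\|\sum_k1_{I_k}(t)U(t,0)\psi_k\Bigr\|_Z^2\lsm\sum_k\|\psi_k\|_2^2
\end{equation}
for disjoint intervals $I_k$. Then $\bigl\|\int_{t_0}^tU(t,s)f(s)\,ds\bigr\|_Z\lsm\|f\|_{L^{p'}_{t,x}}$.
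\end{lem}

\begin{proof}
Let $\|f\|_{p'}=1$ and $z(t)=\int_{t_0}^tU(0,s)f(s)\,ds$. Cut the time axis into $2^j$ intervals on which $f$ has equal norms. By the dual Strichartz estimate, $z=\sum z_j$, where $z_j$ has $O(2^j)$ steps, each of size $O(2^{-j/p'})$. As $p'<2$, the bounds given by \eqref{atom} are summable.
\end{proof}

When $Z$ is $X$ or an $L^2_t$-norm, \eqref{atom} follows at once from the case of a single interval.

\begin{lem}[Local smoothing]\label{L:LS}
Let $B$ be a ball, let $u$ be $e^{it\Delta}\psi$ or $e^{it\Delta_\Omega}\psi$, and let $\hat u(E)=\int e^{itE}u(t)\,dt$. Then
\begin{equation}\label{LS}
\int_0^\infty\la E\ra^{\frac12}\|\hat u(E)\|_{L^2(B)}^2\,dE\lsm_B\|\psi\|_2^2 .
\end{equation}
Moreover, $\|\chi u\|_{L^2(\R;H^{1/2}(\R^d))}\lsm_\chi\|\psi\|_2$ for $\chi\in C^\infty_c(\R^d)$.
\end{lem}

Indeed, the spectral density of either Laplacian, restricted to $B$, has norm $O(\la E\ra^{-1/2})$. For $\Delta_\Omega$ this is a consequence of the non-trapping resolvent estimate, valid for all $d\geq2$; see \cite[\S2]{BGT}. The second claim follows from \eqref{LS} and elliptic regularity.

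\begin{lem}[Restriction to a curved hypersurface, \cite{Tataru,HassellTacy}]\label{L:restrict}
Let $B\supset K$ be an open ball and $\lambda\geq1$. If $(\Delta+\lambda^2)\Phi=0$ in $B$, then $\|\Phi\|_{L^2(\Gamma)}\lsm\lambda^{1/6}\|\Phi\|_{L^2(B)}$.
\end{lem}

\section{Bounded variation of the Dirichlet flow}\label{S:3}

Use normal coordinates $x=\sigma+y\nu(\sigma)$, where $\sigma\in\Gamma$, $|y|\leq y_0$, and $\nu$ points out of $K$. Write $dx=j\,dy\,d\sigma$. If $(\Delta+E)\Phi=0$, then $\phi:=j^{1/2}\Phi$ solves
\begin{equation}\label{ODE}
\phi''+Q(y)\phi=0,\qquad Q(y):=E-L(y).
\end{equation}
Here primes denote $y$-derivatives, and $L(y)$ is a smooth family of self-adjoint elliptic operators of second order on $L^2(\Gamma)$. Its principal symbol is $|(1+yS)^{-1}\xi|^2$, where $S>0$ is the shape operator. By G\aa rding's inequality, there is $c_0>0$ with
\begin{equation}\label{garding}
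Q'(y)\geq c_0L(y)-C .
\end{equation}
We measure the distance to the glancing set by the operator
$$
W_E:=|E-L(0)|+\la L(0)\ra^{\frac23}\sim|Q(0)|+\la E\ra^{\frac23}.
$$

\begin{prop}[Trace estimates]\label{P:trace}
Let $B$ be a large ball and $E\geq0$.

\textup{(i)} If $(\Delta+E)\Phi=0$ in $B\cap\Omega$ and $\Phi|_\Gamma=0$, then
$$
\|W_E^{-1/4}\partial_\nu\Phi\|^2_{L^2(\Gamma)}\lsm\la E\ra^{\frac12}\|\Phi\|_{L^2(B\cap\Omega)}^2 .
$$

\textup{(ii)} If $(\Delta+E)\Phi=0$ in $B$, then
$$
\|W_E^{1/4}\Phi\|^2_{L^2(\Gamma)}\lsm\la E\ra^{\frac12}\|\Phi\|_{L^2(B)}^2 .
$$
\end{prop}

\begin{proof}
For bounded $E$, both claims follow from elliptic regularity. So let $E=\lambda^2$ be large, and put $\mu:=A\lambda^{4/3}$, where $A\geq1$ is a constant chosen in Step~1. Let $\cM$ be the squared norm of $\Phi$ that appears on the right-hand side. Define
$$
|\phi|_k:=\|(2+\lambda^{-2}L(y))^{k/2}\phi\|_{L^2(\Gamma)},
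$$
which is equivalent to $\sum_{i\leq k}\lambda^{-i}\|\phi\|_{H^i(\Gamma)}$, uniformly in $y$. By elliptic regularity,
\begin{equation}\label{ellreg}
\int_0^{y_0}|\phi|_4^2+\lambda^{-2}|\phi'|_0^2\,dy\lsm\cM .
\end{equation}

\textbf{Step 1: An almost monotone quantity.} For $0\leq s\leq1$, let $G_s:=(s^2Q-i\mu)^{-1}$, and write $G=G_1$. Define
$$
a(y):=\mu^{\frac12}\int_0^1\frac{G_s-G_s^*}{2i}\,ds=\alpha(Q(y)),\qquad \alpha(r):=\int_0^1\frac{\mu^{3/2}\,ds}{s^4r^2+\mu^2}.
$$
Then
\begin{equation}\label{alpha}
\alpha(r)\sim(|r|+\mu)^{-\frac12}\qtq{and}2r\alpha'(r)+\alpha(r)=\frac{\mu^{3/2}}{r^2+\mu^2}.
\end{equation}
We set
$$
\cE(y):=\la a\phi',\phi'\ra-\Re\la a'\phi,\phi'\ra+\la(aQ+\tfrac12a'')\phi,\phi\ra .
$$
Since $a$ commutes with $Q$, differentiating and using \eqref{ODE} gives
\begin{equation}\label{Eprime}
\cE'=\Re\la(2Qa'+aQ'+\tfrac12a''')\phi,\phi\ra .
\end{equation}

In each norm $|\cdot|_k$, the operators $\mu G_s$ and $s^2QG_s$ are bounded, as are their adjoints. Also,
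$$
|Q^{(i)}\phi|_k\lsm\lambda^2|\phi|_{k+2}\quad(i\geq1)\qtq{and}|[Q,Q']\phi|_k\lsm\lambda^3|\phi|_{k+3}.
$$
We have $G_s'=-s^2G_sQ'G_s$ and $[Q',G_s]=s^2G_s[Q,Q']G_s$. Hence $Qa'$ differs from $Q\alpha'(Q)Q'$ by an operator of size $\mu^{1/2}\lambda^3\mu^{-2}\leq\lambda$. By \eqref{alpha} and one more commutation, which has the same size,
$$
\Re\la(2Qa'+aQ')\phi,\phi\ra=\mu^{\frac32}\la Q'G\phi,G\phi\ra+O(\lambda|\phi|_3^2).
$$
As $L=\lambda^2-Q$ and $|\la QG\phi,G\phi\ra|\leq\mu^{-1}|\phi|_0^2$, inequality \eqref{garding} yields
\begin{equation}\label{main term}
\Re\la(2Qa'+aQ')\phi,\phi\ra\geq\tfrac12c_0\lambda^2\mu^{\frac32}|G\phi|_0^2-C\lambda|\phi|_3^2 .
\end{equation}

Next consider $a'''$. The terms in $G_s'''$ that contain $Q''$ or $Q'''$ contribute
$$
O\bigl((\lambda^4\mu^{-\frac52}+\lambda^2\mu^{-\frac32})|\phi|_4^2\bigr)=O(\lambda|\phi|_4^2).
$$
The remaining term is $-6s^6G_s(Q'G_s)^3$. We have $|s^2G_s\phi|_k\leq|G\phi|_k$, and likewise for $G_s^*$. Expanding $(3-\lambda^{-2}Q)^3$ shows that $|G\phi|_6\lsm|G\phi|_0+\lambda^{-2}|\phi|_4$. So this term contributes at most a constant times
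$$
\lambda^6\mu^{-\frac32}|G\phi|_6^2\lsm A^{-3}\lambda^2\mu^{\frac32}|G\phi|_0^2+|\phi|_4^2 .
$$
The constants so far do not depend on $A$. We fix $A$ so large that the first summand is absorbed by \eqref{main term}, and conclude that
\begin{equation}\label{mono}
\cE'\geq-C\lambda|\phi|_4^2 .
\end{equation}

\textbf{Step 2: The bound at $y=0$.} The same operator bounds give
$$
|a'\phi|_0\lsm|\phi|_2,\qquad|a''\phi|_0\lsm\mu^{\frac12}|\phi|_4,\qquad|aQ\phi|_0\lsm\lambda|\phi|_1 .
$$
Choose $0\leq\zeta\in C^\infty_c((0,y_0))$ with integral one. By \eqref{ODE},
$$
\int\zeta\la a\phi',\phi'\ra\,dy=\int\zeta\la aQ\phi,\phi\ra-\Re\la(\zeta a)'\phi,\phi'\ra\,dy .
$$
Hence $\int\zeta\cE\,dy\lsm\lambda\cM$ by \eqref{ellreg}. Together with \eqref{mono}, this gives
\begin{equation}\label{E0}
\cE(0)\leq C\lambda\cM .
\end{equation}
In case (i), $\cE(0)=\la a\,\partial_\nu\Phi,\partial_\nu\Phi\ra$, so the claim follows from \eqref{alpha}.

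\textbf{Step 3: Proof of (ii).} Let $\delta:=\mu^{-1/2}$. The layer $\{|y|\leq\delta\}$ is covered by the dilates $s\Gamma$ with $|s-1|\lsm\delta$. Applying Lemma~\ref{L:restrict} to dilates of $\Phi$ and of its derivatives, we obtain
\begin{equation}\label{layer}
\mu^{\frac12}|\phi(0)|_4^2+\mu\int_{-\delta}^\delta|\phi|_2^2\,dy\lsm\mu^{\frac12}\lambda^{\frac13}\cM\lsm\lambda\cM .
\end{equation}
As $\|a^{-1/2}s^2G_s\|\lsm\mu^{-3/4}$, we have $|a^{-1/2}a'\phi|_0\lsm\mu^{1/4}|\phi|_2$. Completing the square in $\phi'$ in \eqref{E0} and using \eqref{layer}, we find
\begin{equation}\label{hyp}
\la aQ\phi,\phi\ra\big|_{y=0}\leq C\lambda\cM .
\end{equation}

It remains to control the negative part of $Q(0)$. For scalar functions $z$ and $b\geq0$,
$$
b|z(0)|^2\lsm\int_{-\delta}^\delta\delta^{-2}|z|^2+\delta^2|z''-b^2z|^2\,dy .
$$
To see this, take a cutoff $\zeta$ at scale $\delta$ with $\zeta(0)=1$, bound the left side by $\int|(\zeta z)'|^2+b^2|\zeta z|^2$, and integrate by parts. We apply this to the component of $\phi$ along each eigenfunction of $Q(0)$ with eigenvalue $-b^2\leq0$. For $|y|\leq\delta$, we have $|\phi''+Q(0)\phi|_0\lsm\delta\lambda^2|\phi|_2$. Since $\delta^4\lambda^4\lsm\mu$, it follows from \eqref{layer} that
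\begin{equation}\label{ell}
\la Q(0)_-^{1/2}\phi(0),\phi(0)\ra\lsm\lambda\cM .
\end{equation}
Finally, $(|r|+\mu)^{1/2}\leq Cr\alpha(r)+C'(r_-^{1/2}+\mu^{1/2})$. Thus (ii) follows from \eqref{layer}, \eqref{hyp}, and \eqref{ell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:var}]
For functions on $\R\times\Gamma$, define
$$
\|h\|_{Y^\pm}^2:=\int_\R\|W_E^{\pm1/4}\hat h(E)\|^2_{L^2(\Gamma)}\,dE .
$$
By density, we need only consider data with compact spectral support. Let $u=e^{it\Delta_\Omega}\psi$ and $v_k=e^{it\Delta}\phi_k$. Their Fourier transforms in time vanish for $E<0$ and solve the Helmholtz equation for almost every $E>0$. By Proposition~\ref{P:trace} and \eqref{LS},
\begin{equation}\label{Ybounds}
\|\partial_\nu u\|_{Y^-}\lsm\|\psi\|_2\qtq{and}\|v_k\|_{Y^+}\lsm\|\phi_k\|_2 .
\end{equation}

Let $I_k=[t_{k-1},t_k)$. We claim that
\begin{equation}\label{cut}
\Bigl\|\sum_k1_{I_k}v_k\Bigr\|_{Y^+}^2\lsm\sum_k\|v_k\|_{Y^+}^2 .
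\end{equation}
If $h=e^{-it\ell}z(t)e(\sigma)$, where $e$ is a unit eigenfunction of $L(0)$ with eigenvalue $\ell$, then $\|h\|_{Y^+}^2\sim\|z\|^2_{\dot H^{1/4}}+\la\ell\ra^{1/3}\|z\|_2^2$. So it suffices to prove \eqref{cut} in $\dot H^{1/4}(\R)$. The squared norm there is a multiple of $\iint|z(t)-z(s)|^2|t-s|^{-3/2}\,ds\,dt$. Thus
$$
\Bigl\|\sum_k1_{I_k}z_k\Bigr\|^2_{\dot H^{1/4}}\lsm\sum_k\Bigl(\|z_k\|^2_{\dot H^{1/4}}+\int_{I_k}\frac{|z_k(t)|^2\,dt}{\dist(t,\partial I_k)^{1/2}}\Bigr),
$$
and Hardy's inequality gives the claim.

By Green's formula, \eqref{Ybounds}, and \eqref{cut},
$$
\Bigl|\sum_k\la\phi_k,w(t_k)-w(t_{k-1})\ra\Bigr|=\Bigl|\int_\R\int_\Gamma\sum_k1_{I_k}\overline{v_k}\,\partial_\nu u\,d\sigma\,dt\Bigr|\lsm\|\psi\|_2\Bigl(\sum_k\|\phi_k\|_2^2\Bigr)^{\frac12}.
$$
The theorem follows by duality.
\end{proof}

\section{Well-posedness theory for several obstacles}\label{S:4}

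From now on, obstacles are convex subsets of space-time. By a \emph{model obstacle} we mean the image, under a frame and a rotation, of one of the sets
$$
\emptyset,\qquad\{x_d\leq0\},\qquad\cP:=\{x_d+t^2\leq0\},\qquad\cC:=\R\times K .
$$
The Avron--Herbst transformation \cite{AvronHerbst}
\begin{equation}\label{AH}
u(t,x)=e^{i(t^3/3-ty)}v(t,x',y),\qquad y=x_d+t^2,
\end{equation}
turns the Dirichlet problem outside $\cP$ into \eqref{stark}. Thus each model obstacle has \emph{rest coordinates}, in which the linear evolution is generated by a self-adjoint operator. The smooth compactly supported functions that vanish on the boundary form a core for this operator. We write $U(t,s)$ for the unitary propagator in the original coordinates.

\begin{lem}[Limiting geometries]\label{L:geom}
Let $\cK_0\in\{\cP,\cC\}$ and $\cK_n=g_n\cK_0$. After passing to a subsequence and composing $g_n$ with a convergent sequence of frames, one of the following holds. In all cases but the first, $0\in\cK_n$.

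Case I: Every compact set is disjoint from $\cK_n$ for large $n$.

Case II: There are $-\infty\leq t_-\leq0\leq t_+\leq\infty$ such that, for large $n$, the set $\cK_n$ contains any given compact subset of $\{t_-<t<t_+\}$ and misses any given compact subset of $\{t<t_-\}\cup\{t>t_+\}$.

Case III: $\cK_n=\R\times N_nK$ with $N_n\to0$.

Case IV: $\cK_n=\{\rho_n\leq0\}$ and $\rho_n\to e\cdot x+q(t)$ in $C^2_{\rm loc}$, where $|e|=1$ and $q$ is a convex polynomial of degree at most two. If $\cK_0=\cP$, then $q$ is affine.

Case V: $\cK_n=\cK_0$.
\end{lem}

\begin{proof}
Unless Case~I holds, we may translate so that $0\in\cK_n$.

Let $\cK_0=\cC$, so that $\cK_n=\{x\in N_nK+b_n+tc_n\}$. Suppose first that $N_n$ is bounded; then so is $b_n$. If $|c_n|\to\infty$, we are in Case~II with $t_\pm=0$. Otherwise we may remove $b_n$ and $c_n$, which leads to Case~III or~V.

Now suppose $N_n\to\infty$. Let $\rho$ be the signed distance to $\Gamma$, negative in $K$, and set
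$$
\rho_n(t,x):=N_n\,\rho\bigl(N_n^{-1}(x-b_n-tc_n)\bigr).
$$
This function is convex, and $1$-Lipschitz in $x$. We may assume that the convex functions $f_n(t):=\rho_n(t,0)$ converge pointwise in $[-\infty,\infty]$. The set where the limit is less than $+\infty$ is an interval containing $0$; call its endpoints $t_\pm$. If the limit is $-\infty$ throughout $(t_-,t_+)$, which may be empty, we are in Case~II.

Otherwise $f_n$ is bounded on some interval. By convexity and the mean value theorem, $f_n$, $f_n'$, and $f_n''$ are then bounded at some bounded sequence of times. We have $f_n'=-\nabla\rho\cdot c_n$ and $f_n''=N_n^{-1}D^2\rho(c_n,c_n)$. As the curvatures are positive, it follows that $|c_n|\lsm N_n^{1/2}$. Hence, on compact sets, all third derivatives of $\rho_n$, and all second derivatives other than $\partial_t^2\rho_n$, are $O(N_n^{-1/2})$. This gives Case~IV.

If $\cK_0=\cP$, then $\cK_n=\{x_d+f_n(t)\leq0\}$ with $f_n$ a convex quadratic. As before, either Case~II holds or $f_n$ converges. An affine limit gives Case~IV. For any other limit, $\cK_n$ is the image of $\cP$ under a convergent sequence of frames, which gives Case~V.
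\end{proof}

We define the limiting obstacle $\cK_\infty$ to be $\emptyset$ in Cases I--III, $\{e\cdot x+q(t)\leq0\}$ in Case~IV, and $\cK_0$ in Case~V. It is always a model obstacle.

\begin{lem}[Well-posedness in the weak topology]\label{L:weak}
Let $J$ be a compact interval, disjoint from $[t_-,t_+]$ in Case~II. Let $u_n$ solve $(i\partial_t+\Delta)u_n=f_n$ on $J$, with Dirichlet conditions outside $\cK_n$. Suppose $u_n$ is bounded in $L^\infty_tL^2_x$ and $f_n\rightharpoonup f$ in $L^{p'}(J)$. Then, along a subsequence, $u_n(t)\rightharpoonup v(t)$ for every $t\in J$, where $v$ solves the Dirichlet problem outside $\cK_\infty$ with forcing $f$.
\end{lem}

\begin{lem}[Linear estimates]\label{L:lin}
If $(i\partial_t+\Delta)u=f$ on $I\ni t_0$, with Dirichlet conditions outside a model obstacle, then
$$
\|u\|_{L^p(I)}+\|u\|_{X(I)}\lsm\|u(t_0)\|_2+\|f\|_{L^{p'}(I)}.
$$
\end{lem}

\begin{proof}[Proof of Lemmas~\ref{L:weak} and~\ref{L:lin}]
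Call $\varphi(t,x)$ a test function if it is smooth, compactly supported in $x$, and zero on the boundary of the obstacle. We restrict test functions to the exterior region. A solution with forcing $f$ obeys
\begin{equation}\label{weak}
\tfrac d{dt}\la\varphi,u\ra=\la(\partial_t-i\Delta)\varphi,u\ra-i\la\varphi,f\ra .
\end{equation}
Conversely, because of the core described above, a bounded weakly continuous function that obeys \eqref{weak} is determined by its value at one time.

Given a test function $\varphi$ for $\cK_\infty$, we construct $\varphi_n$, admissible in \eqref{weak} for $\cK_n$, such that
$$
\varphi_n\to\varphi\ \text{ in }L^\infty_t(L^2\cap L^p),\qquad(\partial_t-i\Delta)\varphi_n\to(\partial_t-i\Delta)\varphi\ \text{ in }L^\infty_tL^2 .
$$
In Cases I, II, and V, take $\varphi_n=\varphi$. In Case~IV, write $\varphi=(e\cdot x+q)\chi$ with $\chi$ smooth and take $\varphi_n=\rho_n\chi$. In Case~III, let $\varphi_n(t)$ be the $H^1$-orthogonal projection of $\varphi(t)$ onto $H^1_0(\R^d\setminus N_nK)$. These projections converge strongly to the identity, since points have zero capacity when $d\geq2$. Moreover, $(1-\Delta)\varphi_n=(1-\Delta)\varphi$ outside $N_nK$, and $H^1\subset L^p$. So $\varphi_n$ has the required properties.

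By \eqref{weak} and the Arzel\`a--Ascoli theorem, a subsequence of $u_n(t)$ converges weakly at all times, and the limit obeys \eqref{weak} outside $\cK_\infty$. This proves Lemma~\ref{L:weak} when $f_n=0$.

For $\cC$, the homogeneous bound in $X$ is Theorem~\ref{T:var}. The half-space and $\cP$ are Case~IV limits of images of $\cC$: take $K$ to be the unit ball and $\rho_n=|x+ne_d-tc_n|-n$, with $c_n=0$ or $c_n=\sqrt{2n}\,e_1$. So the bound holds for them by weak lower semicontinuity. Lemmas~\ref{L:X} and~\ref{L:CK} now give Lemma~\ref{L:lin}. In particular, Duhamel's formula defines a solution for any $f\in L^{p'}$. By the uniqueness above, this completes the proof of Lemma~\ref{L:weak}.
\end{proof}

Together with the inequality
\begin{equation}\label{Fdiff}
|F(u)-F(v)|\lsm(|u|+|v|)^{p-2}|u-v|,
\end{equation}
Lemma~\ref{L:lin} gives the usual local theory outside each model obstacle; see, for example, \cite{Clay}. Solutions exist locally, are unique, conserve mass, and can be continued for as long as their $L^p$ norm is finite. Small data give global solutions with small norm. Also, $\|u\|_{X(I)}\lsm\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^p(I)}^{p-1}$. The same arguments give the following.

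\begin{lem}[Perturbation theory]\label{L:stab}
Let $\tilde u$ solve the nonlinear equation outside a model obstacle on $I\ni t_0$, up to an error $f$, and let $\|\tilde u\|_{L^p(I)}\leq\Lambda$. Suppose
$$
\|U(t,t_0)(u_0-\tilde u(t_0))\|_{L^p(I)}+\|f\|_{L^{p'}(I)}\leq\eps\leq\eps_0(\Lambda).
$$
Then the solution with $u(t_0)=u_0$ exists on $I$, and
$$
\|u-\tilde u\|_{L^p(I)}\lsm_\Lambda\eps,\qquad\|u-\tilde u\|_{L^\infty_tL^2_x}\lsm_\Lambda\|u_0-\tilde u(t_0)\|_2+\eps .
$$
This holds uniformly over nonlinearities that vanish at zero and obey \eqref{Fdiff}.
\end{lem}

\section{Induction on the mass}\label{S:5}

Fix $\cK_0\in\{\cP,\cC\}$. Let $\Lambda(M)$ be the supremum of $\|u\|_{L^p(I)}$ over all solutions outside $\cK_0$ with $\|u\|_2\leq M$, and let
$$
M_c:=\sup\{M:\Lambda(M)<\infty\}>0 .
$$
In rest coordinates, the frames that fix $\cC$ are generated by time translations and phase rotations. For $\cP$, there are also translations and boosts in $x'$. We call these the \emph{symmetries}.

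\begin{prop}[Existence of a compact solution]\label{P:compact}
Suppose $M_c<\infty$. If $\cK_0=\cC$, suppose also that Theorem~\ref{T:stark} holds. Then there is a global solution outside $\cK_0$, of norm $M_c$, whose orbit in rest coordinates is precompact in $L^2$ modulo symmetries.
\end{prop}

We need two lemmas. The first is the inductive step. It applies equally to every image of $\cK_0$ under a frame.

\begin{lem}[Removing a weak linear wave]\label{L:remove}
Suppose $M_c<\infty$. For each $c>0$ there are $\delta,\Lambda_0>0$ with the following property. Let $u$ be a solution on $I\ni t_0$ with $\|u\|_2\leq M_c+\delta$. Suppose there is $\psi$, supported outside the obstacle at time $t_0$, with
$$
\|\psi\|_2\leq1,\qquad|\la\psi,u(t_0)\ra|\geq c,\qquad\|U(t,t_0)\psi\|_{L^p(I)}\leq\delta .
$$
Then $\|u\|_{L^p(I)}\leq\Lambda_0$.
\end{lem}

\begin{proof}
For small $\delta$, the function $u(t_0)-\la\psi,u(t_0)\ra\psi$ has squared norm at most $M_c^2-c^2/2$. It therefore generates a global solution whose $L^p$ norm is bounded in terms of $c$. Apply Lemma~\ref{L:stab}.
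\end{proof}

The second lemma is a form of conservation of momentum for $L^2$ solutions.

\begin{lem}[Solutions do not turn around]\label{L:turn}
Let $v$ solve the equation on $\R^d$, and let $e^{-it\Delta}v(t)\to\phi_\pm$ as $t\to\pm\infty$. If $\hat\phi_+$ and $\hat\phi_-$ are supported on opposite sides of a hyperplane, then $v=0$.
\end{lem}

\begin{proof}
After a rotation and a boost, $\hat\phi_\pm$ is supported in $\{\pm\xi_d\geq0\}$. Suppose $v\neq0$. Write $v_h$ for the translate $v(\cdot+he_d)$, and let $\omega(h):=\|(\phi_-)_h-\phi_-\|_2$, which is positive for $h\neq0$. By Theorem~\ref{T:Dodson}, \eqref{Fdiff}, and Lemma~\ref{L:lin} on finitely many intervals,
\begin{equation}\label{vh}
\|v_h-v\|_{L^p(\R)}+\|v_h-v\|_X\lsm\omega(h).
\end{equation}
As the Fourier supports are disjoint, Duhamel's formula gives
\begin{equation}\label{omega}
\omega(h)\leq\|(\phi_+-\phi_-)_h-(\phi_+-\phi_-)\|_2\lsm\bigl\|(|v|+|v_h|)^{p-2}(v_h-v)\bigr\|_{L^{p'}(\R)} .
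\end{equation}

Suppose $h/\omega(h)\to0$ along some sequence; then $h\to0$. The functions $(v_h-v)/\omega(h)$ tend to zero as distributions. By \eqref{vh} and Lemma~\ref{L:X}, they are bounded in $L^p$ and tend to zero in $L^2_{\rm loc}$. The weight in \eqref{omega} converges in $L^{p/(p-2)}$, so it can be approximated by a bounded function of compact support. Hence the right side of \eqref{omega} is $o(\omega(h))$, which is absurd. Thus $\omega(h)\lsm|h|$. In particular, $\xi_d\hat\phi_\pm\in L^2$.

Next, $\frac d{dt}\Im\la v,v_h\ra=\Re\la F(v),v_h-v_{-h}\ra$. As $\int|v_{\pm h}|^p=\int|v|^p$, Taylor's formula gives
$$
|\Re\la F(v),v_{\pm h}-v\ra|\lsm\int(|v|+|v_{\pm h}|)^{p-2}|v_{\pm h}-v|^2\,dx .
$$
Integrating in time and using \eqref{vh}, we obtain
$$
\int\sin(h|\xi_d|)\bigl(|\hat\phi_+|^2+|\hat\phi_-|^2\bigr)\,d\xi=O(h^2).
$$
Dividing by $h$ and letting $h\to0$ shows that $\phi_\pm=0$, a contradiction.
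\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:compact}]
Consider solutions $u_n$ on compact intervals $I_n\ni t_n$ such that
\begin{equation}\label{critical}
\limsup_{n\to\infty}\|u_n\|_2\leq M_c,\qquad\|u_n\|_{L^p(I_n\cap\{\pm(t-t_n)\geq0\})}\to\infty\ \text{ for both signs}.
\end{equation}
Such sequences exist by the definition of $M_c$. We will prove the following.

\smallskip
\noindent$(*)$ \emph{Modulo symmetries, a subsequence of $u_n(t_n)$ converges in $L^2$. The limit has norm $M_c$, and its maximal solution $v$ has infinite $L^p$ norm in both time directions.}
\smallskip

The proposition follows from this. Indeed, $(*)$ applies to $v$ itself with any sequence of times $t_n$, so the orbit of $v$ is precompact modulo symmetries. The local existence time is then bounded below along the orbit, so $v$ is global.

\textbf{Step 1: Choice of frame.} For $k\in\Z$ and large $n$, define $t_n^k$ by $\int_{t_n}^{t_n^k}\int|u_n|^p\,dx\,dt=k$. Apply Lemma~\ref{L:X}(iii) to the restriction of $u_n$ to $[t_n^0,t_n^1)$, and adjust the resulting frames $g_n$ by Lemma~\ref{L:geom}. We work in these frames without changing notation. Thus $u_n$ is a solution outside $\cK_n$, with propagator $U_n$.

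We may assume $t_n^k\to t^k\in[-\infty,\infty]$ for each $k$. Let $T_\pm:=\lim_{k\to\pm\infty}t^k$. On compact subintervals of $(T_-,T_+)$, the $u_n$ are bounded in $L^p$ and in $X$. So we may assume that $u_n\to v$ in $L^2_{\rm loc}$, and then $F(u_n)\rightharpoonup F(v)$. By construction, $v$ is not identically zero on $(t^0,t^1)$.

By Lemma~\ref{L:weak}, $v$ is a solution outside $\cK_\infty$ on $(T_-,T_+)$, and $u_n(t)\rightharpoonup v(t)$ for each such $t$. In Case~II, this holds only for $t\notin[t_-,t_+]$, while $v=0$ on $(t_-,t_+)$. In that case we may assume, after reversing time, that $v\neq0$ on the interval $(\max\{T_-,t_+\},T_+)$, and we restrict attention to it.

For every $s\in(T_-,T_+)$, we have
\begin{equation}\label{long}
\lim_{k\to\infty}\ \liminf_{n\to\infty}\ \|u_n\|_{L^p([s,t_n^k])}=\infty .
\end{equation}

\textbf{Step 2: Bounded limits cannot radiate.} Suppose $v$ has finite $L^p$ norm near $T_+$. We first show that $T_+=\infty$. If not, then $v(t)$ has a nonzero limit in $L^2$ as $t\uparrow T_+$. Choose a unit vector $\psi\in C^\infty_c$ that is not orthogonal to this limit, and whose support avoids $\cK_n$ at all times near $T_+$, for large $n$. Let $s=T_+-\eps$. The constant function $\psi$ solves the linear equation with error $\Delta\psi$, so
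$$
\|U_n(t,s)\psi\|_{L^p([s,s+2\eps])}\lsm\eps^{1/p}.
$$
On the other hand, $\la\psi,u_n(s)\ra\to\la\psi,v(s)\ra$, which stays away from zero as $\eps\to0$. For small $\eps$, Lemma~\ref{L:remove} contradicts \eqref{long}.

Thus $T_+=\infty$. By the bound in $X$, we have $e^{-it\Delta}v(t)\to\phi_+$, and $\phi_+\neq0$ by conservation of mass. Call $\xi_0$ \emph{escaping} if there are $\eps,T>0$ such that the cone
$$
\{(t,x):t\geq T,\ |x-2t\xi_0|\leq\eps t\}
$$
misses $\cK_n$ for all large $n$. We claim that
\begin{equation}\label{norad}
\hat\phi_+=0\quad\text{almost everywhere on the open set of escaping frequencies.}
\end{equation}
Otherwise there are an escaping $\xi_0$ and a function $\psi$, with $\hat\psi\in C^\infty_c(\{|\xi-\xi_0|<\eps/8\})$ and $\|\psi\|_2=1$, such that $\la\psi,\phi_+\ra\neq0$. Let $\Psi$ be $e^{it\Delta}\psi$, cut off smoothly to the cone. By non-stationary phase, both $\Psi-e^{it\Delta}\psi$ and $(i\partial_t+\Delta)\Psi$ are $O(t^{-10})$ in $L^2$. Hence, as $s\to\infty$,
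$$
\limsup_{n\to\infty}\|U_n(t,s)\Psi(s)\|_{L^p([s,\infty))}\to0\qtq{and}\la\Psi(s),v(s)\ra\to\la\psi,\phi_+\ra .
$$
For large $s$, Lemma~\ref{L:remove} again contradicts \eqref{long}. This proves \eqref{norad}. Except in Case~II, the same statements hold backward in time.

\textbf{Step 3: Case I does not occur.} Here $v$ has finite norm by Theorem~\ref{T:Dodson}, so $T_\pm=\pm\infty$. Let $z_n$ be the point of $\cK_n$ nearest to the origin of $\R^{1+d}$. We may assume $z_n/|z_n|\to(\nu_0,\nu')$. By convexity, $\cK_n\subset\{z:z\cdot z_n>0\}$. So $\xi$ is escaping forward in time if $\nu_0+2\nu'\cdot\xi<0$, and backward in time if $\nu_0+2\nu'\cdot\xi>0$. If $\nu'=0$, then one of $\phi_\pm$ vanishes by \eqref{norad}. If $\nu'\neq0$, then Lemma~\ref{L:turn} applies. Either way $v=0$, a contradiction.

\textbf{Step 4: The remaining cases.} Now $0\in\cK_n$. By convexity, $\xi$ is escaping as soon as some point $(T,2T\xi)$ with $T>0$ has a neighborhood that misses $\cK_n$ for large $n$. So almost every $\xi$ is escaping, except in Case~IV with $q(t)=q_0+q_1t$. In that case, $\xi$ is escaping when $2e\cdot\xi+q_1>0$. Moreover, $\hat\phi_+$ vanishes where $2e\cdot\xi+q_1<0$, because $v$ vanishes on $\cK_\infty$ and the mass of $e^{it\Delta}\phi_+$ at frequency $\xi$ travels with velocity $2\xi$. In every case, then, \eqref{norad} would force $\phi_+=0$. Hence $v$ has infinite $L^p$ norm near $T_+$.

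In Cases II and III, this contradicts Theorem~\ref{T:Dodson}. In Case~IV with $q$ affine, it contradicts the same theorem after a boost and an odd reflection. In Case~IV with $q$ quadratic, we have $\cK_0=\cC$, and it contradicts Theorem~\ref{T:stark}.

So we are in Case~V, the frames $g_n$ are symmetries, and $v$ has infinite norm near both $T_+$ and $T_-$. By the definition of $M_c$, it follows that $\|v\|_2=M_c$. Therefore $u_n(s)\to v(s)$ strongly. By Lemma~\ref{L:stab}, $u_n\to v$ in $C_tL^2_x\cap L^p$ on compact subintervals of $(T_-,T_+)$. Pick $s\in(t^0,t^1)$, and then $s'\in(T_-,s)$ with $\|v\|_{L^p([s',s])}>1$. Then $s'<t_n^0<s$ for large $n$, and so $u_n(t_n^0)\to v(t^0)$. This proves $(*)$.
\end{proof}

\section{Non-existence of compact solutions}\label{S:6}

\begin{prop}[Rigidity]\label{P:rigid}
A global solution to \eqref{NLS} or \eqref{stark} whose orbit is precompact in $L^2$ modulo symmetries is zero.
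\end{prop}

Suppose $w$ is a nonzero solution of this kind. Set $(\kappa,\gamma)=(0,\frac32)$ for \eqref{NLS} and $(\kappa,\gamma)=(1,4)$ for \eqref{stark}. In both cases, we write $x=(x',y)$ and $D_y=-i\partial_y$; for \eqref{NLS}, the $y$-axis may point in any direction. Where $y$ is large, $w$ solves
$$
(i\partial_t+\Delta+\kappa y)w=F(w).
$$
Constants may now depend on $w$. By compactness and the local theory, the Strichartz norms of $w$ on unit intervals are uniformly bounded, and
\begin{equation}\label{tight}
\lim_{\delta\to0}\sup_t\|w\|_{L^p([t,t+\delta])}=0,\qquad\lim_{R\to\infty}\eta(R)=0,\quad\eta(R):=\sup_t\|w(t)\|_{L^2(y>R)} .
\end{equation}
By Lemma~\ref{L:stab}, any sequence of time translates of $w$ has a subsequence that converges on compact intervals, modulo symmetries, in $C_tL^2_x\cap L^p$. We call the resulting solutions \emph{limits} of $w$. They have the same mass as $w$.

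\subsection{Estimates far from the obstacle}

\begin{lem}[Long-time local estimates]\label{L:far}
Let $R$ be large and let $I$ be an interval of length $R^\gamma$. If $\kappa=1$, then
\begin{equation}\label{far1}
\int_I\|w(t)\|^2_{L^2(3R<y<6R)}\,dt\lsm R .
\end{equation}
If $\kappa=0$ and $\chi_R(x)=\chi_0(x/R)$ with $\chi_0\in C^\infty_c(\{y>3\})$, then
\begin{equation}\label{far0}
\int_I\bigl\||D_y|^{\frac12}(\chi_Rw(t))\bigr\|_2^2\,dt\lsm R .
\end{equation}
\end{lem}

\begin{proof}
Let $S(t)=e^{it(\Delta+\kappa y)}$ on $\R^d$. By \eqref{AH}, it obeys the free Strichartz estimates.

\textbf{Step 1: Incoming and outgoing waves.} Let $I=[t_0,t_1]$ have length at most $(3R)^\gamma$. Let $\chi(y)$ be a smooth cutoff at scale $R$, equal to $0$ for $y<R$ and to $1$ for $y>2R$. Then
$$
(i\partial_t+\Delta+\kappa y)(\chi w)=\chi F(w)+f,\qquad f:=2\partial_y(\chi'w)-\chi''w .
$$
Let $w^-$ and $w^+$ solve the linear equation on $\R^d$ with forcing $\chi F(w)$ alone, and agree with $\chi w$ at $t_0$ and $t_1$, respectively. Choose a smooth $b$ that equals $1$ on $(-\infty,-1]$ and $0$ on $[1,\infty)$. Put $\lambda:=R^{-3/4}$, $P_-:=b(D_y/\lambda)$, and $P_+:=1-P_-$. Then
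\begin{equation}\label{inout}
\chi w=P_-w^-+P_+w^++r,
\end{equation}
where
$$
r(t)=-i\int_{t_0}^tP_-S(t-s)f(s)\,ds+i\int_t^{t_1}P_+S(t-s)f(s)\,ds .
$$

Apart from the unitary factor $e^{i\tau\Delta_{x'}}$, the operator $P_-S(\tau)$ has kernel
$$
\frac1{2\pi}e^{i\kappa(\tau\tilde y-\tau^3/3)}\int b(\xi/\lambda)\,e^{i[(y-\tilde y+\kappa\tau^2)\xi-\tau\xi^2]}\,d\xi .
$$
Suppose $z:=y-\tilde y\geq R$ and $0\leq\tau\leq(3R)^\gamma$. On the support of the integrand, $\xi\leq\lambda$. If $\kappa=0$, then $\tau\lambda\ll R$; if $\kappa=1$, then $2\tau\lambda\leq\frac12\tau^2+2$. So the derivative of the phase is at least a constant times $\Theta:=z+\kappa\tau^2+\tau|\xi|$. Each integration by parts gains a factor $(\lambda\Theta)^{-1}\lsm z^{-1/4}$ or $\tau\Theta^{-2}\lsm z^{-1/2}$. Hence the kernel, and its derivatives in $y$ and $\tilde y$, are $O(z^{-m})$ for every $m$. The same holds for $P_+S(\tau)$ with $\tau\leq0$. By Schur's test,
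\begin{equation}\label{rsmall}
\sup_{t\in I}\ \|r(t)\|_{L^2(y>3R)}+\|\partial_yr(t)\|_{L^2(y>3R)}\lsm_mR^{-m}\quad\text{for every }m .
\end{equation}
By \eqref{inout}, each non-endpoint Strichartz norm of $r$ on $I$ is bounded by a power of $R$. Interpolating, we see that $r$ is also $O(R^{-m})$ in $L^p(I\times\{y>3R\})$.

\textbf{Step 2: Bounds on long intervals.} For $0<\theta\leq1$, let
$$
\beta(R):=\sup_{|I|=\theta R^\gamma}\|w\|_{L^p(I\times\{y>R\})} .
$$
The operators $P_\pm$ are bounded on $L^p$, uniformly in $R$. So Step~1 and the Strichartz inequality give
$$
\beta(3R)\leq C\bigl(\eta(R)+R^{-1}\bigr)+C\beta(R)^{p-1},
$$
with $C$ independent of $\theta$. Fix $\beta_0>0$ with $C\beta_0^{p-2}\leq\frac12$. Using \eqref{tight}, choose $R_1$ so that the first term is at most $\beta_0/2$ for $R\geq R_1$, and then choose $\theta$ so that $\beta(R_1)\leq\beta_0$. By induction, $\beta(3^jR_1)\leq\beta_0$ for all $j\geq0$. Consequently,
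\begin{equation}\label{farLp}
\|F(w)\|_{L^{p'}(I\times\{y>R\})}\lsm1\qtq{whenever}R\geq R_1\text{ and }|I|=R^\gamma .
\end{equation}

\textbf{Step 3: Conclusion.} We use the linear estimate
\begin{equation}\label{kato}
\sup_y\int_\R\bigl\||D_y|^{\frac{1-\kappa}2}P_\pm S(t)\psi(\cdot,y)\bigr\|_{L^2_{x'}}^2\,dt\lsm\|\psi\|_2^2 .
\end{equation}
The factor $e^{it\Delta_{x'}}$ can be removed, so this is a one-dimensional statement. For $\kappa=0$, it is the sharp Kato smoothing estimate \cite{KPV}. For $\kappa=1$, the Fourier transform of $S(t)\psi$ is $e^{-i\xi^3/3}h(\xi-t)$, with $\|h\|_2=\|\hat\psi\|_2$. Thus $P_-S(t)\psi(y)$ is a convolution in $t$, whose multiplier consists of integrals $\int b(\xi/\lambda)e^{i(s\xi-\xi^3/3)}\,d\xi$. These are bounded uniformly in $s$ and $\lambda$ by van der Corput's lemma. The same applies to $P_+$.

By \eqref{farLp} and Lemma~\ref{L:CK}, the bound \eqref{kato} holds on $I$ with $w^\pm$ in place of $S(t)\psi$ and with right side $O(1)$. We integrate this over $|y|\lsm R$ and use \eqref{inout} and \eqref{rsmall}. For $\kappa=1$, this gives \eqref{far1}. For $\kappa=0$, there is also the commutator $[|D_y|^{1/2},\chi_R]$, whose norm on $L^2$ is $O(R^{-1/2})$. It contributes $O(R^{-1}|I|)=O(R^{1/2})$, and \eqref{far0} follows.
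\end{proof}

\subsection{The accelerating wall}

\begin{proof}[Proof of Proposition~\ref{P:rigid} for \eqref{stark}]
By \eqref{far1}, the time average of $\int_{3R<y<6R}y^2|w|^2$ over long intervals is $O(R^{-1})$. We sum over dyadic $R$. Thus, for each $Y$, the average of $\|yw(t)\|^2_{L^2(y<Y)}$ over all sufficiently long intervals is bounded by a constant $C_0$ independent of $Y$.

Fix $T>0$. For each $Y$, there is a time $t_Y$ such that the values of this quantity at $t_Y$ and $t_Y+T$ sum to at most $2C_0$. Letting $Y\to\infty$, we obtain a limit $v$ of $w$ with
\begin{equation}\label{ends}
\|yv(0)\|_2^2+\|yv(T)\|_2^2\leq2C_0 .
\end{equation}

Extend $v$ to be odd in $y$. It then solves $\mathcal Lv=F(v)$ on $\R^d$, where $\mathcal L:=i\partial_t+\Delta+|y|$. As $|y|-\la y\ra$ is bounded, Strichartz estimates for $\mathcal L$ hold locally in time, by \cite{Fujiwara}. The boosted function
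$$
v^\xi(t,x):=e^{i(y\xi-t\xi^2)}v(t,x',y-2t\xi)
$$
solves the same equation with potential $|y-2t\xi|$. This differs from $|y|$ by $O(T|\xi|)$ on $[0,T]$. By \eqref{ends}, \eqref{Fdiff}, and Strichartz estimates on finitely many subintervals, $v^\xi-v=O_T(|\xi|)$ in $L^\infty_tL^2_x\cap L^p([0,T])$. Hence $(y+2it\partial_y)v$ belongs to this space. Starting from time $T$ instead, so does $(y+2i(t-T)\partial_y)v$. Therefore both $yv$ and $\partial_yv$ belong to it.

These two functions solve
$$
\mathcal L(yv)=yF(v)+2\partial_yv\qtq{and}\mathcal L(\partial_yv)=\partial_yF(v)-\sgn(y)v,
$$
with right sides in $L^{p'}_{t,x}+L^1_tL^2_x$. So we may differentiate their inner products. This gives $\frac d{dt}\|yv\|_2^2=4\Im\la yv,\partial_yv\ra$ and
$$
\frac{d^2}{dt^2}\|yv\|_2^2=\int8|\partial_yv|^2+4|y||v|^2+4\tfrac{p-2}p|v|^p\,dx\gtrsim\|v\|_2^2 ,
$$
because $-\partial_y^2+|y|$ is strictly positive. Hence the left side of \eqref{ends} is at least $cT^2$, with $c>0$ independent of $T$. For large $T$ this is a contradiction.
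\end{proof}

\subsection{The stationary obstacle}

\begin{proof}[Proof of Proposition~\ref{P:rigid} for \eqref{NLS}]
Take a smooth partition of unity $1=\sum_{j\geq0}\chi_j$, where $\chi_0$ has compact support, and where $\chi_j$, for $j\geq1$, is a dyadic rescaling of a fixed bump supported in a distant annulus. Split each such $\chi_j$ into boundedly many pieces supported in narrow cones. Each piece lies in a half-space $\{x\cdot e>c2^j\}$ for every $e$ in some basis of $\R^d$. So \eqref{far0} shows that the average of $\|\chi_jw(t)\|_{\dot H^{1/2}}$ over long intervals is $O(2^{-j/4})$. For $j=0$, the average is bounded by Lemmas~\ref{L:LS} and~\ref{L:CK}, applied on unit intervals.

We sum in $j$ and choose times as in the previous proof. For each $T\in\mathbb N$, this produces a limit $u$ of $w$ with
\begin{equation}\label{ends2}
\|u(0)\|_{H^{1/2}(\R^d)}+\|u(T)\|_{H^{1/2}(\R^d)}\leq C_0,
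\end{equation}
where $C_0$ does not depend on $T$. By compactness, there are also $R_0,c_1>0$ such that every limit of $w$ obeys
\begin{equation}\label{lower}
\int_t^{t+1}\int_{|x|<R_0}|u|^p\,dx\,ds\geq c_1\quad\text{for all }t .
\end{equation}

To apply a Morawetz inequality, we approximate $u$ by regular solutions. As $u(0)$ vanishes on $K$, it belongs to the domain of $(1-\Delta_\Omega)^{1/4}$; see \cite{LionsMagenes}. So $\psi_j:=1_{[0,4^j]}(-\Delta_\Omega)u(0)$ obeys
$$
\|\psi_j-u(0)\|_2=o(2^{-j/2})\qtq{and}\|\psi_j\|_{H^1}=o(2^{j/2}).
$$
Let $F_j(z):=\min\{|z|,m_j\}^{p-2}z$, where $m_j\geq j$ is so large that $F_j(u)-F(u)$ has norm at most $2^{-j}$ in $L^{p'}([0,T])$. As $F_j$ is globally Lipschitz, the equation with this nonlinearity and with data $\psi_j$ has a global solution $u_j\in C_t(H^2\cap H^1_0)$. By Lemma~\ref{L:stab}, conservation of energy, and the Gagliardo--Nirenberg inequality,
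$$
\|u_j-u\|_{L^\infty_tL^2_x\cap L^p([0,T])}=o(2^{-j/2})\qtq{and}\|u_j\|_{L^\infty_tH^1_x}=o(2^{j/2}).
$$
Let $P_{\leq2^j}$ be the Littlewood--Paley projection on $\R^d$, and let $t\in\{0,T\}$. By \eqref{ends2}, the function $u_j(t)-P_{\leq2^j}u(t)$ is $o(2^{-j/2})$ in $L^2$ and $o(2^{j/2})$ in $H^1$. Hence $u_j(t)\to u(t)$ in $H^{1/2}(\R^d)$.

For $R\geq R_0+1$, let $a(x):=(R^2+|x|^2)^{1/2}$ and $\mathcal A_j(t):=\Im\int\overline{u_j}\,\nabla a\cdot\nabla u_j\,dx$. Then $|\mathcal A_j|\lsm\|u_j\|_{H^{1/2}}^2$. The Morawetz identity of Lin and Strauss \cite{LinStrauss}, with its boundary term (cf.\ \cite{PV}), reads
\begin{align*}
\frac{d\mathcal A_j}{dt}&=\int_\Omega2D^2a(\nabla u_j,\nabla\overline{u_j})-\tfrac12(\Delta^2a)|u_j|^2+\tfrac{p-2}p(\Delta a)\min\{|u_j|,m_j\}^p\,dx\\
&\quad+\int_\Gamma(\nu\cdot\nabla a)|\partial_\nu u_j|^2\,d\sigma .
\end{align*}
The Hessian term is non-negative. So is the boundary term, because $K$ is convex and contains the origin. Moreover, $|\Delta^2a|\lsm R^{-3}$ and $\Delta a\geq a^{-1}$. We integrate over $[0,T]$ and let $j\to\infty$. By \eqref{ends2} and \eqref{lower},
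$$
T\bigl(c\,c_1R^{-1}-CR^{-3}\|w\|_2^2\bigr)\lsm C_0^2 .
$$
Choosing first $R$ and then $T$ large gives a contradiction.
\end{proof}

\section{Proofs of Theorems~\ref{T:main} and~\ref{T:stark}}\label{S:7}

\begin{proof}[Proof of Theorem~\ref{T:stark}]
Take $\cK_0=\cP$. Propositions~\ref{P:compact} and~\ref{P:rigid} show that $M_c=\infty$. By \eqref{AH}, this is the required a priori bound, and the local theory then gives global existence and uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Take $\cK_0=\cC$. Theorem~\ref{T:stark} is now available, so the same two propositions give $M_c=\infty$. Hence every solution is global and obeys $\|u\|_{L^p(\R\times\Omega)}\leq\Lambda(\|u_0\|_2)<\infty$. Continuous dependence follows from Lemma~\ref{L:stab}. As $F(u)\in L^{p'}(\R)$, the dual Strichartz estimate shows that $e^{-it\Delta_\Omega}u(t)$ converges as $t\to\pm\infty$. Finally, $u\in X$ by Lemma~\ref{L:lin}, so $e^{-it\Delta}u(t)$ converges as well.
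\end{proof}

\begin{thebibliography}{99}

\bibitem{AvronHerbst} J. E. Avron and I. W. Herbst, \emph{Spectral and scattering theory of Schr\"odinger operators related to the Stark effect.} Comm. Math. Phys. \textbf{52} (1977), 239--254.

\bibitem{BegoutVargas} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation.} Trans. Amer. Math. Soc. \textbf{359} (2007), 5257--5282.

\bibitem{BSS} M. Blair, H. Smith, and C. Sogge, \emph{Strichartz estimates and the nonlinear Schr\"odinger equation on manifolds with boundary.} Math. Ann. \textbf{354} (2012), 1397--1430.

\bibitem{Bourgain} J. Bourgain, \emph{Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case.} J. Amer. Math. Soc. \textbf{12} (1999), 145--171.

\bibitem{BGT} N. Burq, P. G\'erard, and N. Tzvetkov, \emph{On nonlinear Schr\"odinger equations in exterior domains.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004), 295--318.

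\bibitem{ChristKiselev} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations.} J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{Dodson3} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\geq3$.} J. Amer. Math. Soc. \textbf{25} (2012), 429--463.

\bibitem{Dodson2} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$.} Duke Math. J. \textbf{165} (2016), 3435--3516.

\bibitem{Enss} V. Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering. I.} Comm. Math. Phys. \textbf{61} (1978), 285--291.

\bibitem{Fujiwara} D. Fujiwara, \emph{Remarks on convergence of the Feynman path integrals.} Duke Math. J. \textbf{47} (1980), 559--600.

\bibitem{HHK} M. Hadac, S. Herr, and H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.

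\bibitem{HassellTacy} A. Hassell and M. Tacy, \emph{Semiclassical $L^p$ estimates of quasimodes on curved hypersurfaces.} J. Geom. Anal. \textbf{22} (2012), 74--89.

\bibitem{HerrKwak} S. Herr and B. Kwak, \emph{Global well-posedness of the cubic nonlinear Schr\"odinger equation on $\mathbb T^2$.} Invent. Math. (2026).

\bibitem{Ivanovici} O. Ivanovici, \emph{On the Schr\"odinger equation outside strictly convex obstacles.} Anal. PDE \textbf{3} (2010), 261--293.

\bibitem{IP} O. Ivanovici and F. Planchon, \emph{On the energy critical Schr\"odinger equation in 3D non-trapping domains.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{27} (2010), 1153--1177.

\bibitem{Jao} C. Jao, \emph{Refined mass-critical Strichartz estimates for Schr\"odinger operators.} Anal. PDE \textbf{13} (2020), 1955--1994.

\bibitem{JKV} C. Jao, R. Killip, and M. Visan, \emph{Mass-critical inverse Strichartz theorems for 1d Schr\"odinger operators.} Rev. Mat. Iberoam. \textbf{35} (2019), 703--730.

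\bibitem{KenigMerle} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case.} Invent. Math. \textbf{166} (2006), 645--675.

\bibitem{KPV} C. Kenig, G. Ponce, and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations.} Indiana Univ. Math. J. \textbf{40} (1991), 33--69.

\bibitem{KTV} R. Killip, T. Tao, and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data.} J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.

\bibitem{Clay} R. Killip and M. Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity.} Clay Math. Proc. \textbf{17} (2013), 325--437.

\bibitem{KVZ:obstacle} R. Killip, M. Visan, and X. Zhang, \emph{Quintic NLS in the exterior of a strictly convex obstacle.} Amer. J. Math. \textbf{138} (2016), 1193--1346.

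\bibitem{KVZ} R. Killip, M. Visan, and X. Zhang, \emph{Finite-dimensional approximation and non-squeezing for the cubic nonlinear Schr\"odinger equation on $\R^2$.} \texttt{arXiv:1606.07738}.

\bibitem{KochTataru} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators.} Comm. Pure Appl. Math. \textbf{58} (2005), 217--284.

\bibitem{LSZ} D. Li, H. Smith, and X. Zhang, \emph{Global well-posedness and scattering for defocusing energy-critical NLS in the exterior of balls with radial data.} Math. Res. Lett. \textbf{19} (2012), 213--232.

\bibitem{LinStrauss} J. E. Lin and W. Strauss, \emph{Decay and scattering of solutions of a nonlinear Schr\"odinger equation.} J. Funct. Anal. \textbf{30} (1978), 245--263.

\bibitem{LionsMagenes} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value problems and applications. Vol. I.} Springer-Verlag, 1972.

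\bibitem{MerleVega} F. Merle and L. Vega, \emph{Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D.} Int. Math. Res. Not. \textbf{8} (1998), 399--425.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications.} Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{PV2} F. Planchon and L. Vega, \emph{Scattering for solutions of NLS in the exterior of a 2D star-shaped obstacle.} Math. Res. Lett. \textbf{19} (2012), 887--897.

\bibitem{Tataru} D. Tataru, \emph{On the regularity of boundary traces for the wave equation.} Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{26} (1998), 185--206.

\bibitem{Wang} J. Wang, \emph{A new proof of global well-posedness for the mass-critical nonlinear Schr\"odinger equation and its extension to Hamiltonian systems.} Preprint \texttt{arXiv:2611.41180}.

\end{thebibliography}
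\end{document}
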